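\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\LL}{\mathcal L}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\re}{\operatorname{Re}}

\title[Dirichlet Problem]{The $L^p$ Dirichlet Problem for Elliptic Systems on Lipschitz Domains: Ranges Independent of the Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the $L^p$ Dirichlet problem for a real symmetric second order elliptic system of $m$ equations on a Lipschitz domain in $\R^n$ is solvable for $2\le p<p_m$, where $p_m>2$ depends on $m$ alone. Under the Legendre condition one may take $p_m=2m^2/(m^2-1)$, and $p_m-2$ is then sharp up to a factor less than $2$. For such systems the exponent $\frac{2(n-1)}{n-3}$ is optimal if $10\le n\le m^2+m+1$, and is not optimal if $n>m^2+2m$.
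\end{abstract}

\maketitle

\section{Introduction}

Let $\Omega\subset\R^n$, $n\ge4$, be a bounded Lipschitz domain with connected boundary. Let $(\LL u)^r=-a_{ij}^{rs}D_iD_ju^s$, $1\le r,s\le m$, be a system of $m\ge2$ equations whose coefficients are real constants with $a_{ij}^{rs}=a_{ji}^{sr}$. Its symbol is the symmetric matrix $A(\xi)=(a_{ij}^{rs}\xi_i\xi_j)$, on which we impose the Legendre--Hadamard condition
\begin{equation}\label{LH}
\mu|\xi|^2I\le A(\xi)\le\mu^{-1}|\xi|^2I,\qquad \xi\in\R^n,
\end{equation}
with $\mu>0$. We are concerned with the problem
\begin{equation}\label{DP}
\LL u=0\ \text{ in }\Omega,\qquad u=f\ \text{ on }\partial\Omega,\qquad (u)^*\in L^p(\partial\Omega).
\end{equation}
Here $(u)^*(Q)=\sup\{|u(x)|:\ x\in\Omega,\ |x-Q|<2\operatorname{dist}(x,\partial\Omega)\}$, and the boundary values are nontangential limits. We call \eqref{DP} \emph{solvable} if for each $f\in L^p(\partial\Omega)$ it has a unique solution, and $\|(u)^*\|_p\le C\|f\|_p$.

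Shen \cite{S1} proved that \eqref{DP} is solvable for
\begin{equation}\label{Shen}
2-\varepsilon<p<\frac{2(n-1)}{n-3}+\varepsilon,\qquad \varepsilon=\varepsilon(n,m,\mu,\Omega)>0 .
\end{equation}
The exponent $\frac{2(n-1)}{n-3}$ tends to $2$ as $n\to\infty$. We show that for a fixed number of equations the range of solvability does not shrink in this way. The result is strongest under the \emph{Legendre condition}, which we use in the form
\begin{equation}\label{Leg}
A(\xi)\eta\cdot\eta\ \text{ is a sum of squares of real bilinear forms in }(\xi,\eta).
\end{equation}
This means that $\LL$ can be written with coefficients such that $a_{ij}^{rs}\zeta_i^r\zeta_j^s\ge0$ for all real matrices $\zeta$. If $m=2$, then \eqref{Leg} follows from \eqref{LH}; see \cite{C}.

\begin{theorem}\label{main}
Assume \eqref{LH}, and let $\varepsilon$ be as in \eqref{Shen}.

{\rm(a)} Problem \eqref{DP} is solvable for $2-\varepsilon<p<2+\frac1{5m^3}$.

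{\rm(b)} If \eqref{Leg} also holds, then \eqref{DP} is solvable for
\[
2-\varepsilon<p<\frac{2n_*}{n_*-2},\qquad n_*=\min\Big\{n-1,\ n-\frac nm+m+1,\ 2m^2\Big\}.
\]
In particular it is solvable for $2-\varepsilon<p<\frac{2m^2}{m^2-1}$.
\end{theorem}

The upper endpoint in (a), and the endpoint $\frac{2m^2}{m^2-1}$ in (b), do not depend on $n$, $\mu$ or $\Omega$. For example, every system of two equations is covered for $2\le p<8/3$, in all dimensions. The next theorem shows that $m^2$ is the correct order in (b).

\begin{theorem}\label{counter}
Let $d=6$ or $9\le d\le m^2+m$. Let $n\ge d+1$ and $p>\frac{2d}{d-2}$. Then there are a system of $m$ equations satisfying \eqref{LH} and \eqref{Leg}, and a bounded Lipschitz domain in $\R^n$ with connected boundary, for which \eqref{DP} is not solvable.
\end{theorem}

Let $p(n,m)$ be the supremum of those $p$ for which \eqref{DP} is solvable for all systems of $m$ equations satisfying \eqref{LH} and \eqref{Leg}, and all $\Omega\subset\R^n$ as above. The two theorems give the following.

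\begin{corollary}\label{cor}
For $m\ge2$ and $n\ge10$,
\[
\frac4{\min\{n-1,\,2m^2\}-2}\ \le\ p(n,m)-2\ \le\ \frac4{\min\{n-1,\,m^2+m\}-2}.
\]
Moreover, $p(n,m)=\frac{2(n-1)}{n-3}$ if $n\le m^2+m+1$, and $p(n,m)>\frac{2(n-1)}{n-3}$ if $n>m^2+2m$.
\end{corollary}

The two bounds differ by a factor less than $2$. We have not found the exact value of $p(n,m)$ for $n>m^2+m+1$. Under \eqref{LH} alone a gap between $m^{-3}$ and $m^{-2}$ remains; it would be closed if Lemma \ref{gauss} below held with $\kappa=Cm$.

We recall the earlier work. For a single equation, \eqref{DP} is solvable for $2-\varepsilon<p\le\infty$ by Dahlberg's theorem \cite{D}. For systems, the case of $p$ near $2$ is due to \cite{DKV,FKV,G}, and the full range in dimension three goes back to \cite{DK}. In \cite{S2} Shen characterized solvability by a reverse H\"older inequality, and showed that a boundary decay estimate is sufficient. We use both results. The closest result to Theorem \ref{main} that we know is that of Dindo\v s, Li and Pipher \cite{DLP}. They obtain solvability for $2\le p<p_0\frac{n-1}{n-2}$, where $p_0$ is the $p$-ellipticity exponent of the system. This can improve \eqref{Shen} in high dimensions, but $p_0$ depends on the coefficients and may be arbitrarily close to $2$, even if $m=2$. For singular solutions in cones we refer to \cite{MNP,KMR}.

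The proof of Theorem \ref{main} follows Maz'ya's method of weighted positivity \cite{M,LM}, with a new weight. Up to a constant factor, the weight is the convolution kernel of a negative power of $\det A(D)$. As in the theory of Riesz distributions \cite{FK}, we write it as an integral of heat kernels over the cone of positive $m\times m$ matrices. This cone has dimension $m(m+1)/2$, which is why $m^2$ takes the place of $n$. Positivity is reduced to a G\aa rding inequality for Gaussian measure whose constant does not depend on $n$.

For Theorem \ref{counter} we regard points of $\R^d$ as matrices with $m$ columns and at most $m+1$ rows, and start from a degenerate system. A duality argument produces a homogeneous solution of this system with a positive matrix potential. The potential is then replaced by small holes, by the method of Cioranescu and Murat \cite{CM}.

Section 2 contains the Gaussian inequality, and Section 3 the proof of Theorem \ref{main}. The degenerate system is studied in Section 4. Theorem \ref{counter} is proved in Section 5.

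\section{A G\aa rding Inequality for Gaussian Measure}

Since $\LL$ is determined by its symbol, we may assume in Sections 2 and 3 that the matrices $a_{ij}=(a_{ij}^{rs})$ are symmetric and that $a_{ij}=a_{ji}$. Put $a(\nabla v,\nabla w)=a_{ij}D_jv\cdot D_iw$. This form need not be nonnegative, even under \eqref{Leg}. Let
\begin{equation}\label{kappa}
\kappa=\frac{m-1}2\quad\text{if \eqref{Leg} holds},\qquad \kappa=9m^2\quad\text{otherwise}.
\end{equation}

\begin{lemma}\label{gauss}
Suppose that $\tr A(\xi)=|\xi|^2$, and let $\gamma$ be the standard Gaussian measure on $\R^n$. Then, for $w\in C_0^\infty(\R^n;\R^m)$,
\[
\int a(\nabla w,\nabla w)\,d\gamma\ge-\kappa\int|w|^2\,d\gamma .
\]
\end{lemma}

\begin{proof}
By density we may take $w$ to be a polynomial. The linear map sending each monic Hermite polynomial to its leading monomial commutes with $D_j$. It carries the inner product of $L^2(\gamma)$ to the Fischer inner product, in which the adjoint of $D_j$ is multiplication by $z_j$. Hence it suffices to show that the symmetric operator
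\[
T=a_{ij}z_iD_j,
\]
acting on $\R^m$-valued homogeneous polynomials of degree $k$, has no eigenvalue below $-\kappa$.

Suppose first that \eqref{Leg} holds. The polynomials in question form the space $\R^m\otimes\operatorname{Sym}^k\R^n$. On it $T=\sum_{l=1}^k\mathsf a_{0l}$, where $\mathsf a=a_{ij}\otimes e_ie_j^T$ acts on $\R^m\otimes\R^n$, and the subscripts indicate the factor $\R^m$ and the $l$-th factor $\R^n$. Write $A(\xi)=C(\xi)C(\xi)^T$, where the $m\times N$ matrix $C(\xi)$ is linear in $\xi$. The trace condition says that $C:\R^n\to\R^m\otimes\R^N$ is an isometry, and
\[
a_{ij}^{rs}=\tfrac12\sum_\nu\big(C_i^{r\nu}C_j^{s\nu}+C_i^{s\nu}C_j^{r\nu}\big).
\]
Let $F$ be the flip on $\R^m\otimes\R^m$, and let $E=\sum_{r,s}e_re_s^T\otimes e_re_s^T\ge0$. The last formula shows that $\sum_l\mathsf a_{0l}$ is the compression of $\frac12\sum_l(E_{0l}+F_{0l})\otimes I$ by the isometry $I\otimes C^{\otimes k}$. The operator $\sum_lF_{0l}$ on $(\R^m)^{\otimes(k+1)}$ is a Jucys--Murphy element. Its eigenvalues are contents (column number minus row number) of boxes of Young diagrams \cite{OV}. By Schur--Weyl duality, only diagrams with at most $m$ rows occur. Hence $\sum_lF_{0l}\ge1-m$, and $T\ge-\frac{m-1}2$.

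In the general case we argue at a maximum point of the eigenfunction; a similar device is used for de Finetti theorems in \cite{JWX}. Let $Tw=-\lambda w$ with $\lambda>0$ and $w\ne0$. For $z,\zeta\in\mathbb C^n$ and $v\in\mathbb C^m$ put
\[
A(z,\zeta)=a_{ij}z_i\zeta_j,\qquad M(z)=\lambda I+A(z,\bar z),\qquad\|v\|_z=|M(z)^{1/2}v|.
\]
The matrix $A(z,\bar z)=A(\re z)+A(\operatorname{Im}z)$ is real, and $0\le A(z,\bar z)\le|z|^2I$. Since $z\mapsto(\bar v\cdot A(z,\bar z)v)^{1/2}$ is a seminorm,
\[
\|v\|_z\le(1+|\zeta|\lambda^{-1/2})\|v\|_{z+\zeta}.
\]
Let $z$ be a point at which $e^{-|z|^2/2}\|w(z)\|_z$ is largest. Normalize $w$ so that $\|w(z)\|_z=1$, and write $M=M(z)$. The entire function $\phi(\zeta)=e^{-\bar z\cdot\zeta}w(z+\zeta)$ satisfies
\[
\|\phi(\zeta)\|_z\le c:=e^{1/2}(1+\lambda^{-1/2})\qquad\text{for }|\zeta|\le1 .
\]
Write $\phi=\sum_r\phi^rf_r$, where $f_1,\dots,f_m$ are real vectors that are orthonormal for $\|\cdot\|_z$. By Cauchy's estimate, $|\nabla\phi^r(0)|\le c$. At the point $z$ the equation $Tw=-\lambda w$ reads
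\begin{equation}\label{atmax}
Mw(z)=-\sum_{r=1}^mA\big(z,\nabla\phi^r(0)\big)f_r .
\end{equation}
For every $s>0$,
\[
\pm2\re A(z,\zeta)\le sA(z,\bar z)+s^{-1}A(\zeta,\bar\zeta)\le\big(s+s^{-1}|\zeta|^2\lambda^{-1}\big)M,
\]
and the same holds for $\operatorname{Im}A(z,\zeta)$. Therefore $|M^{-1/2}A(z,\zeta)f_r|\le\sqrt2\,|\zeta|\lambda^{-1/2}$. Applying $M^{-1/2}$ to \eqref{atmax}, we obtain $\lambda^{1/2}\le\sqrt{2e}\,m(1+\lambda^{-1/2})$. As $m\ge2$, this forces $\lambda^{1/2}\le3m$.
\end{proof}

For a positive definite $m\times m$ matrix $S$, define the $n\times n$ matrix $C_S$ and the Gaussian density $G_S$ by
\[
\xi\cdot C_S\xi=\tr(SA(\xi)),\qquad\widehat{G_S}(\xi)=e^{-\xi\cdot C_S\xi}.
\]
The substitutions $x=(2C_S)^{1/2}y$ and $w=S^{1/2}\tilde w$ lead to the symbol
\begin{equation}\label{change}
\tilde A(\xi)=S^{1/2}A(C_S^{-1/2}\xi)S^{1/2},
\end{equation}
whose trace is $|\xi|^2$ and which inherits \eqref{Leg} from $A$. Thus Lemma \ref{gauss} gives, without any normalization,
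\[
\int G_S\,a(\nabla w,\nabla w)\,dx\ge-\frac\kappa2\int G_S\,S^{-1}w\cdot w\,dx .
\]
After two integrations by parts this becomes
\begin{equation}\label{GS}
\int G_S\,w\cdot\LL w\,dx\ge\frac12\int\big(-a_{ij}D_iD_jG_S-\kappa\,G_SS^{-1}\big)w\cdot w\,dx .
\end{equation}

\section{The Dirichlet Problem}

With $\kappa$ as in \eqref{kappa}, let
\[
\alpha_0=\min\Big\{m(m+1)+2m\kappa,\ \ n-\frac nm+2+2\kappa\Big\}.
\]

\begin{lemma}\label{weight}
Let $\alpha_0<\alpha<n$. There are $c>0$ and $h\in C^1(\R^n\setminus\{0\})$ such that $|h|+|x||\nabla h|\le C|x|^{\alpha-n}$ and
\[
\int h\,w\cdot\LL w\,dx\ge c\int|x|^{\alpha-n-2}|w|^2\,dx\qquad\text{for all }w\in C_0^\infty(\R^n;\R^m).
\]
\end{lemma}

\begin{proof}
Suppose first that $\alpha=m(m+1)+2m\beta$ with $\beta>\kappa$. Let
\[
h(x)=\int_{S>0}G_S(x)(\det S)^\beta\,dS,\qquad H(x)=\int_{S>0}G_S(x)\,S^{-1}(\det S)^\beta\,dS,
\]
where $dS$ is Lebesgue measure on the symmetric matrices. By \eqref{LH}, $C_S$ is comparable to $(\tr S)I$. Hence
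\[
|\nabla^jG_S(x)|\le C_j(\tr S)^{-(n+j)/2}e^{-c|x|^2/\tr S}.
\]
Also $(\det S)^{\beta-1}$ is locally integrable on the closed cone, since $\beta>0$. As $\alpha<n$, it follows that both integrals converge absolutely for $x\ne0$, together with their derivatives in $x$. The functions $h$ and $H$ are homogeneous of degrees $\alpha-n$ and $\alpha-n-2$, and $H$ is positive definite.

For a symmetric matrix $Z$, the derivative of $G_S$ with respect to $S$ in the direction $Z$ is $\tr(Za_{ij})D_iD_jG_S$. The derivative of $(\det S)^\beta$ in that direction is $\beta\tr(ZS^{-1})(\det S)^\beta$. We integrate by parts in $S$. There are no boundary terms, because $\beta>0$ and $\alpha<n$, and we obtain
\[
-a_{ij}D_iD_jh=\beta H .
\]
Now integrate \eqref{GS} against $(\det S)^\beta dS$. Fubini's theorem applies since $\alpha>2$, and
\[
\int h\,w\cdot\LL w\,dx\ge\frac{\beta-\kappa}2\int Hw\cdot w\,dx .
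\]
This proves the lemma in the first case.

Suppose next that $b=n-\alpha$ satisfies $0<b<\frac nm-2-2\kappa$. We normalize $A$ by operator scaling \cite{Gu}. The function $\log\det C_S-\frac nm\log\det S$ is invariant under dilations of $S$. On $\{\tr S=1\}$ it tends to $+\infty$ as $\det S\to0$, so it has a minimum. The conclusion of the lemma is not affected by the linear changes of variables in \eqref{change}. We may thus assume that the minimum is at $S=I$, and that $C_I=I$. The vanishing of the derivative there gives $\sum_ia_{ii}=\frac nmI$. Also $A(\xi)\le|\xi|^2I$, since $\tr A(\xi)=|\xi|^2$.

Now $G_{sI}$ is the usual heat kernel. Let $h=\int_0^\infty G_{sI}\,s^{\alpha/2-1}ds=c|x|^{-b}$. Then $\int_0^\infty G_{sI}\,s^{\alpha/2-2}ds=2b|x|^{-2}h$, and
\[
-a_{ij}D_iD_jh=b|x|^{-2}h\Big(\frac nmI-(b+2)A(x/|x|)\Big)\ge b|x|^{-2}h\Big(\frac nm-b-2\Big)I .
\]
Integrating \eqref{GS}, with $S=sI$, against $s^{\alpha/2-1}ds$, we obtain
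\[
\int h\,w\cdot\LL w\,dx\ge\frac b2\Big(\frac nm-b-2-2\kappa\Big)\int|x|^{-2}h|w|^2\,dx . \qedhere
\]
\end{proof}

The next lemma requires no regularity of the boundary.

\begin{lemma}\label{decay}
Let $\alpha_0<\alpha<n$, let $\mathcal U\subset\R^n$ be open, and write $B_r=B(x_0,r)$. Suppose that $u\in H^1(\mathcal U\cap B_R)$ is a weak solution of $\LL u=0$, and that $\varphi u\in H_0^1(\mathcal U)$ for all $\varphi\in C_0^\infty(B_R)$. Then, for $0<r<R$,
\begin{equation}\label{morrey}
\int_{\mathcal U\cap B_r}|u|^2\,dx\le C\Big(\frac rR\Big)^{n+2-\alpha}\int_{\mathcal U\cap B_R}|u|^2\,dx,
\end{equation}
where $C$ depends only on $\LL$ and $\alpha$.
\end{lemma}

\begin{proof}
We may assume that $x_0=0$ and $r<R/8$. Let $h_r$ be the convolution of $h$ with a smooth probability density supported in $B_r$. Averaging the inequality of Lemma \ref{weight} over translations gives
\[
r^{\alpha-n-2}\int_{B_r}|w|^2\,dx\le C\int a\big(\nabla w,\nabla(h_rw)\big)\,dx .
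\]
Since $h_r$ is smooth, this extends to compactly supported $w\in H^1(\R^n)$. Take $w=\varphi u$, where $\varphi\in C_0^\infty(B_{3R/4})$, $\varphi=1$ on $B_{R/2}$ and $|\nabla\varphi|\le C/R$. The equation gives $\int a(\nabla u,\nabla(h_r\varphi^2u))\,dx=0$. Subtracting this, we find that the last integral equals
\[
\int\Big\{a\big(u\otimes\nabla\varphi,\nabla(h_r\varphi u)\big)-a\big(\nabla u,\,h_r\varphi\,u\otimes\nabla\varphi\big)\Big\}dx .
\]
On the support of $\nabla\varphi$ we have $|h_r|+R|\nabla h_r|\le CR^{\alpha-n}$. By Caccioppoli's inequality, the integral is at most $CR^{\alpha-n-2}\int_{\mathcal U\cap B_R}|u|^2dx$.
\end{proof}

We shall use the following results of \cite{G}. Problem \eqref{DP} is solvable for $p$ near $2$, and for Lipschitz data the solution satisfies $(\nabla u)^*\in L^2(\partial\Omega)$. In that case $u\in H^1(\Omega)$. By approximation, every weak solution in $H^1(\Omega)$ is the solution of \eqref{DP}, with $p=2$, whose data is its trace.

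\begin{proof}[\bf Proof of Theorem \ref{main}]
We apply \cite[Theorem 1.10]{S2}, which states the following. Suppose that, for some $\lambda\in(0,n]$ and $C,R_0>0$,
\begin{equation}\label{criterion}
\int_{\Omega\cap B(Q,r)}|v|^2\,dx\le C\Big(\frac rR\Big)^\lambda\int_{\Omega\cap B(Q,R)}|v|^2\,dx
\end{equation}
whenever $Q\in\partial\Omega$, $0<r<R<R_0$, $\LL v=0$ in $\Omega$, $(v)^*\in L^2(\partial\Omega)$ and $v=0$ on $\partial\Omega\cap B(Q,R)$. Then \eqref{DP} is solvable for $2<p<2+\frac4{n-\lambda}$.

Let $\alpha_0<\alpha<n$, and let $v$ be such a solution. Approximate its boundary values in $L^2$ by Lipschitz functions that vanish on $\partial\Omega\cap B(Q,R/2)$. The corresponding solutions belong to $H^1(\Omega)$ and converge to $v$ in $L^2(\Omega)$. Lemma \ref{decay} applies to them in $B(Q,R/2)$, and gives \eqref{criterion} with $\lambda=n+2-\alpha$. Letting $\alpha\downarrow\alpha_0$, we obtain solvability for
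\[
2<p<2+\frac4{\alpha_0-2},
\]
provided $\alpha_0<n$. If $\alpha_0\ge n$, this range is contained in \eqref{Shen}, which also covers $2-\varepsilon<p\le2$.

In all cases $\alpha_0-2\le18m^3+m^2+m-2\le20m^3$, which gives (a). Under \eqref{Leg} we have $\alpha_0=\min\{2m^2,\,n-\frac nm+m+1\}$. Together with \eqref{Shen}, this gives (b).
\end{proof}

\begin{remark}
By \cite{KS}, the $L^q$ regularity problem is solvable if and only if \eqref{DP} is solvable for $p=q/(q-1)$. Thus, under \eqref{Leg}, the regularity problem is solvable for $\frac{2m^2}{m^2+1}<q\le2$ in every dimension.
\end{remark}

\section{A Degenerate System}

In this section $3m\le d\le m(m+1)$ and $k=\lceil d/m\rceil$, so that $3\le k\le m+1$. We identify $\R^d$ with the space of $k\times m$ matrices $x=(x_{ir})$ in which the last $km-d$ entries of the last row are zero. The first $k-1$ rows are unrestricted, and so are the first three. Let $D_{ir}=\partial/\partial x_{ir}$, with $D_{ir}=0$ for the missing entries. For $\R^m$-valued $u$ put
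\[
(Bu)_i=\sum_rD_{ir}u^r\quad(1\le i\le k),\qquad\LL_0=B^*B .
\]
The symbol of $\LL_0$ is $\xi^T\xi$. Let $\Sigma$ be the unit sphere of $\R^d$, and let $\lambda_0=1-\frac d2$. Functions on $\Sigma$ are extended homogeneously, and we integrate by parts by means of the formula
\begin{equation}\label{parts}
\int_\Sigma\dv J\,d\sigma=0\qquad\text{for $J$ homogeneous of degree }1-d .
\end{equation}

To an $\R^m$-valued function $U$ we associate the vector fields $X_i=\sum_rU^rD_{ir}$, and we write $X\psi=(X_i\psi)_i$. Then
\[
\dv X_i=(BU)_i,\qquad B(\psi U)=X\psi+\psi BU .
\]
We say that $U$ is \emph{bracket generating} at a point if the $X_i$ and their iterated commutators span $\R^d$ there.

Let $\mathcal V=\{\eta\in\mathbb S^{m-1}:\eta_1>\frac12\}$. For $\eta\in\mathcal V$, let $\Pi_\eta$ be the orthogonal projection onto $\{\xi\in\R^d:\xi\eta=0\}$, a subspace of dimension $d-k$. The gradient of a function of $\Pi_\eta x$ lies in this subspace. Hence
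\begin{equation}\label{wave}
B\big(F(\Pi_\eta x)\,\eta\big)=0
\end{equation}
for every scalar function $F$. Let $\mathcal S$ be the vector space of all functions
\begin{equation}\label{super}
u(x)=\int_{\mathcal V}F(\Pi_\eta x,\eta)\,\eta\,d\eta ,
\end{equation}
where $F$ is smooth on $(\R^d\setminus\{0\})\times\mathcal V$, homogeneous of degree $\lambda_0$ in the first variable, and compactly supported in the second. Fix $x^0\in\Sigma$ whose first three rows have rank at least $2$. Then $|\Pi_\eta x^0|\ge c>0$ for all $\eta$, so each $u\in\mathcal S$ is smooth near $x^0$.

\begin{lemma}\label{bracket}
Some $u\in\mathcal S$ is bracket generating at $x^0$.
\end{lemma}

\begin{proof}
For each $J$, the $J$-jets at $x^0$ of the elements of $\mathcal S$ form a finite-dimensional linear space, which is therefore closed. Letting $F$ concentrate at one $\eta\in\mathcal V$, we see that this space contains the jet of $F_0(\Pi_\eta x)\eta$, for any smooth $F_0$ of degree $\lambda_0$. In particular there are $u\in\mathcal S$ with $u(x^0)\ne0$. Among these, choose one for which the span $E$ at $x^0$ of the $X_i$ and their commutators has the largest dimension. Let $E$ be spanned by commutators of length at most $J$, and suppose that $E\ne\R^d$.

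For $y\in\R^k$ put $X_y=\sum y_iX_i$ and $Y_{y,\eta}=\sum y_i\eta_rD_{ir}$. The vectors $Y_{y,\eta}$, with $\eta\in\mathcal V$ not parallel to $u(x^0)$, span $\R^d$. Choose one of them that is not in $E$. Take $\zeta\perp\eta$ with $\zeta\cdot u(x^0)=1$. Take a unit vector $z\in\R^3\times\{0\}\subset\R^k$ orthogonal to both $y$ and $x^0\zeta$. The linear function $\ell(x)=z\cdot x\zeta$ satisfies
\[
\ell(x)=\ell(\Pi_\eta x),\qquad\ell(x^0)=0,\qquad X_z\ell(x^0)=1,\qquad X_y\ell(x^0)=0 .
\]
Using $F_0(w)=c|w|^{\lambda_0-J}\ell(w)^J$, we find $v\in\mathcal S$ with the same $J$-jet at $x^0$ as $\ell^J\eta$.

Replace $u$ by $u+v$. The commutators of length at most $J$ do not change at $x^0$, since they involve only the $(J-1)$-jet. In $(\operatorname{ad}X_z)^JX_y$, the derivatives of order $J$ of the coefficients occur only in $X_z^J(X_y)-X_z^{J-1}X_y(X_z)$, where the fields in parentheses are differentiated componentwise. So at $x^0$ this commutator changes by $J!\,Y_{y,\eta}\notin E$. This contradicts the choice of $u$.
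\end{proof}

The function $u$ may be singular away from $x^0$. The condition $k\le m+1$ allows us to cut off the singularities at a small cost.

\begin{lemma}\label{cutoff}
There are a closed ball $\Gamma\subset\Sigma$ and $c_0>0$ with the following property. For every $\tau>0$ there is a function $U$, homogeneous of degree $\lambda_0$ and equal on $\Sigma$ to a polynomial, such that:
\begin{enumerate}
\item[(i)] $U$ is bracket generating at each point of $\Gamma$;
\item[(ii)] $\int_\Sigma|BU|^2\,d\sigma<c_0\tau^2$;
\item[(iii)] $\int_\Gamma|X\log\nu|^2\,d\sigma\ge c_0\tau^2$ for every smooth $\nu>0$ on the cone over $\Gamma$ that is homogeneous of degree $\tau$ or $-\tau$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $u$ be given by Lemma \ref{bracket}. Let $Z_1,\dots,Z_d$ be commutators, of length at most $J$, that are independent at $x^0$. Choose a small ball $\Gamma$ about $x^0$. If $U$ has degree $\lambda_0$ and is close to $u$ in $C^{2J}(\Gamma)$, then the corresponding commutators for $U$ are uniformly independent on $\Gamma$. This gives (i).

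For such $U$ write $x\cdot\nabla=\sum c_lZ_l$, so that $\pm\tau=\sum c_lZ_l\log\nu$. Multiply by a fixed smooth function of degree $-d$, supported in the interior of the cone over $\Gamma$ and with integral $1$ over $\Sigma$. Expand each $Z_l$ into products of the $X_i$. The functions $X_i\log\nu$ are homogeneous, so by \eqref{parts} we may remove all factors but the last. We obtain $\pm\tau=\int_\Gamma P\cdot X\log\nu\,d\sigma$, with $|P|\le C$ uniformly in $U$ and $\nu$. This gives (iii), with $c_0$ independent of $\tau$ and $U$.

It remains to find smooth $U_R$ of degree $\lambda_0$, equal to $u$ near $\Gamma$ for large $R$, with $\int_\Sigma|BU_R|^2d\sigma\to0$. Indeed, a polynomial that is close to $U_R$ in $C^{2J}(\Sigma)$ then has all three properties.

Let $\chi$ be smooth, with $0\le\chi\le1$, $\chi=1$ on $(-\infty,\frac12]$ and $\chi=0$ on $[1,\infty)$. With $F$ as in \eqref{super}, put
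\[
U_R(x)=\int_{\mathcal V}F(\Pi_\eta x,\eta)\,\chi\Big(\frac1R\log\frac{|x|}{|\Pi_\eta x|}\Big)\,\eta\,d\eta .
\]
By \eqref{wave}, only the derivatives of $|x|$ contribute to $BU_R$. Hence, for $1\le|x|\le2$,
\begin{equation}\label{BU}
|BU_R(x)|\le\frac CR\int_{\{\eta\in\mathcal V:\ |\Pi_\eta x|\ge e^{-R}\}}|\Pi_\eta x|^{\lambda_0}\,d\eta .
\end{equation}
Write the square of the last integral as a double integral in $\eta,\eta'$. By symmetry it suffices to consider the region where $|\Pi_{\eta'}x|\ge t:=|\Pi_\eta x|\ge e^{-R}$.

Let $s$ be the length of the vector formed by the first $k-1$ components of $x\eta$. Looking at the first $k-1$ rows, we see that $|\Pi_{\eta'}x|\ge cs|\eta-\eta'|-t$. Hence $|\Pi_{\eta'}x|\ge c(t+s|\eta-\eta'|)$ in the region considered. Since $0\le k-3\le m-2$ and $\lambda_0+k-2<0$, the integral in $\eta'$ is at most
\[
C\int_0^2(t+s\theta)^{\lambda_0}\theta^{m-2}d\theta\le C\int_0^\infty(t+s\theta)^{\lambda_0}\theta^{k-3}d\theta=Ct^{\lambda_0+k-2}s^{2-k}.
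\]
After multiplication by $t^{\lambda_0}$ this becomes $Ct^{k-d}s^{2-k}$. For fixed $\eta$, the numbers $t$ and $s$ are the lengths of the projections of $x$ onto two orthogonal subspaces, of dimensions $d-k$ and $k-1$. So the integral of $t^{k-d}s^{2-k}$ over $\{|x|\le2,\ t\ge e^{-R}\}$ is at most $CR$. By \eqref{BU} and homogeneity, $\int_\Sigma|BU_R|^2d\sigma\le C/R$.
\end{proof}

\begin{lemma}\label{sub}
Let $\tau>0$, and let $U$ be as in Lemma \ref{cutoff}. There is a smooth function $\psi$ on $\R^d\setminus\{0\}$, homogeneous of degree $\tau$ and positive somewhere, such that
\[
U\cdot\LL_0(\psi U)<0\qquad\text{on }\{\psi\ge0\}.
\]
\end{lemma}

\begin{proof}
We first cut off the set where $U$ is not bracket generating. Let $\mathcal R$ be the Noetherian ring of polynomials in $x/|x|$, and let $Y_i=|x|^{d/2}X_i$. The $Y_i$ and their commutators have coefficients in $|x|\mathcal R$, and they map $\mathcal R$ into itself. Let $\mathcal I$ be the ideal generated by the functions $|x|^{-d}\det(Z_1,\dots,Z_d)$, where the $Z_l$ run through these fields. The identity
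\[
Y_i\det(Z_1,\dots,Z_d)=\sum_l\det(Z_1,\dots,[Y_i,Z_l],\dots,Z_d)+(\dv Y_i)\det(Z_1,\dots,Z_d)
\]
shows that $Y_i\mathcal I\subset\mathcal I$. Let $g$ be the sum of the squares of a finite set of generators of $\mathcal I$. Then $|Xg|\le Cg$ on $\Sigma$, and $U$ is bracket generating exactly where $g>0$.

Let $\mathcal O$ be the component of $\{x\in\Sigma:g>0\}$ that contains $\Gamma$. Put $\varphi=1_{\mathcal O}\,\chi(-R^{-1}\log g)$, with $\chi$ as before, and extend it with degree $0$. Then $\varphi\in C_0^\infty(\mathcal O)$ and $|X\varphi|\le C/R$ on $\Sigma$. By (ii) we may fix $R$ so large that $\varphi=1$ on $\Gamma$ and
\begin{equation}\label{small}
\int_\Sigma|B(\varphi U)|^2\,d\sigma<c_0\tau^2 .
\end{equation}

Consider the formally self-adjoint scalar operator
\[
\mathcal P\psi=U\cdot\LL_0(\psi U)+\theta\psi=-\sum_iX_i\big(X_i\psi+(BU)_i\psi\big)+\theta\psi .
\]
Here $\theta\ge0$ is smooth and homogeneous of degree $-d$. We choose it to vanish on $\operatorname{supp}\varphi$, and to be so large on $\Sigma\setminus\mathcal O$ that $\mathcal P(|x|^\tau)>0$ there.

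We claim that no smooth $\nu>0$ of degree $\pm\tau$ on the cone over $\mathcal O$ satisfies $\mathcal P\nu\ge0$. If one did, we could multiply by $\varphi^2/\nu$ and use \eqref{parts} to get
\[
0\le\int_\Sigma B(\nu U)\cdot B(\varphi^2\nu^{-1}U)\,d\sigma=\int_\Sigma\Big\{|B(\varphi U)|^2-|X\varphi-\varphi X\log\nu|^2\Big\}d\sigma .
\]
This contradicts \eqref{small} and (iii).

Next we show that $\mathcal P\psi<0$ on $\Sigma$ for some smooth $\psi$ of degree $\tau$. If not, the Hahn--Banach theorem gives a nonzero measure $\nu\ge0$ on $\Sigma$ that annihilates $\mathcal P\psi$ for all such $\psi$. Extended with degree $-\tau$, this measure is a distribution solution of $\mathcal P\nu=0$ in $\R^d\setminus\{0\}$. On the cone over $\mathcal O$ the fields $X_i$ satisfy H\"ormander's condition. So $\nu$ is smooth there by \cite{H}, and it is either positive or identically zero there by Bony's strong maximum principle \cite{B}. The claim excludes the first case. In the second case $\nu$ is carried by $\Sigma\setminus\mathcal O$, and $\int\mathcal P(|x|^\tau)\,d\nu>0$. This is a contradiction.

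The function $\psi$ is positive somewhere. Otherwise $\nu=-\psi\ge0$ would satisfy $\mathcal P\nu>0$. Since $\mathcal P\nu\le0$ at any zero of $\nu$, we would have $\nu>0$, contrary to the claim. Finally, $U\cdot\LL_0(\psi U)<-\theta\psi\le0$ on $\{\psi\ge0\}$.
\end{proof}

\section{Singular Solutions in Lipschitz Cones}

For $\delta>0$ and $N\ge d$, let $\LL_\delta=\LL_0-\delta\Delta$ on $\R^N$, where $\LL_0$ acts in the first $d$ variables. This system satisfies \eqref{LH} and \eqref{Leg}. In this section $a$ denotes its positive definite form
\[
a(\nabla u,\nabla v)=a_{il}D_lu\cdot D_iv=Bu\cdot Bv+\delta\,\nabla u\cdot\nabla v .
\]

Let $\omega$ be an open subset of $\mathbb S=\mathbb S^{N-1}$, and let $V\ge0$ be a measurable real symmetric matrix function on $\omega$. Put
\[
\mathcal H=\Big\{v\in H_0^1(\omega;\mathbb C^m):\ \int Vv\cdot\bar v\,d\sigma<\infty\Big\}\subset H^1(\mathbb S).
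\]
We call $\lambda\in\mathbb C$ an \emph{exponent} of the pair $(\omega,V)$ if there is a nonzero $u\in\mathcal H$ with
\begin{equation}\label{pencil}
\int_{\mathbb S}\Big\{a\big(\nabla(r^\lambda u),\nabla(r^{2-N-\lambda}\bar v)\big)+Vu\cdot\bar v\Big\}d\sigma=0\qquad\text{for all }v\in\mathcal H,
\end{equation}
where $r=|x|$. Then $r^\lambda u$ is a weak solution of $(\LL_\delta+r^{-2}V)(r^\lambda u)=0$ in the cone over $\omega$, with zero Dirichlet data.

Let $\mathfrak q(u,v)=\int_{\mathbb S}\{a(\nabla_{\mathbb S}u,\nabla_{\mathbb S}\bar v)+u\cdot\bar v\}\,d\sigma$, a coercive form on $H^1(\mathbb S)$. Define $G:H^{-1}(\mathbb S)\to\mathcal H$ by
\[
\mathfrak q(Gf,v)+\int V\,Gf\cdot\bar v\,d\sigma=\langle f,v\rangle\qquad\text{for all }v\in\mathcal H .
\]
The norm of $G:H^{-1}(\mathbb S)\to H^1(\mathbb S)$ is bounded independently of $(\omega,V)$. We write $(\omega_j,V_j)\to(\omega,V)$ if $G_jf\to Gf$ weakly in $H^1(\mathbb S)$ for each $f$. This holds, for instance, if $\omega_j=\omega$ and $V_j\to V$ almost everywhere, either boundedly or increasingly.

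\begin{lemma}\label{persist}
If $(\omega_j,V_j)\to(\omega,V)$ and an open set $\mathcal D\subset\mathbb C$ contains an exponent of $(\omega,V)$, then $\mathcal D$ contains an exponent of $(\omega_j,V_j)$ for some $j$.
\end{lemma}

\begin{proof}
After an integration by parts on $\mathbb S$, the integral of the first term in \eqref{pencil} takes the form $\mathfrak q(u,v)+\langle K_\lambda u,v\rangle$. Here $K_\lambda:L^2(\mathbb S)\to H^{-1}(\mathbb S)$ is a polynomial in $\lambda$ that does not depend on $(\omega,V)$. So the exponents are the points at which the Fredholm operator $I+GK_\lambda$ is not invertible on $L^2$. Taking $v=u$ shows that $1-N/2$ is not an exponent. By the analytic Fredholm theorem, the exponents are isolated.

Let $\lambda_*\in\mathcal D$ be an exponent of $(\omega,V)$. Take a closed disc in $\mathcal D$, centered at $\lambda_*$, with no exponent of $(\omega,V)$ on its boundary. On this boundary the norms of $(I+G_jK_\lambda)^{-1}$ are bounded uniformly for large $j$. Otherwise, along a subsequence, $(I+G_jK_{\lambda_j})u_j\to0$, with $\|u_j\|_2=1$ and $\lambda_j\to\lambda$ on the boundary. By Rellich's theorem we may assume that $u_j\to u$ in $L^2$, and then $(I+GK_\lambda)u=0$, which is impossible.

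If no $(\omega_j,V_j)$ had an exponent in the disc, the maximum principle would give $\|u\|_2\le C\|(I+G_jK_{\lambda_*})u\|_2$ for all $u$ and all large $j$. Letting $j\to\infty$, we would find that $I+GK_{\lambda_*}$ is injective, a contradiction.
\end{proof}

We now take $N=d$ and replace potentials by holes. For a unit vector $\eta\in\R^m$, let $z\in\R^3$ consist of the first three components of $x\eta$. Put
\[
M_\eta=\eta\otimes\eta+\delta I,\qquad\pi_\eta(x)=\frac{(z_1,z_2)}{|z|+z_3},\qquad\rho_\eta(x)=\frac1{(|z|+z_3)^2}.
\]
The map $\pi_\eta$ has degree $0$, and is a submersion on the complement $\Sigma_\eta$ of a closed null set in $\Sigma$. The symbol of $\LL_\delta$ at a rank one matrix $y\otimes\eta$ is $|y|^2M_\eta$, and stereographic projection is conformal. Hence, if $w=W\circ\pi_\eta$ with $W$ a function on $\R^2$, then
\begin{equation}\label{scalar}
a_{il}D_iD_lw=(\Delta w)M_\eta,\qquad\Delta w=\rho_\eta\,(\Delta W)\circ\pi_\eta .
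\end{equation}

\begin{lemma}\label{holes}
Let $\omega\subset\Sigma$ be open, let $V\ge0$ be bounded, let $Q\subset\Sigma_\eta$ be a closed ball, and let $c>0$. There are closed sets $K_j$ such that
\[
(\omega\setminus K_j,V)\to(\omega,\ V+c\,1_Q\,\rho_\eta M_\eta).
\]
\end{lemma}

\begin{proof}
We use oscillating test functions as in \cite{CM}. Put $R=1/j$ and $c'=4c/\pi$. Let $W_j=1$ outside the discs of radius $R$ centered at the points of $2R\mathbb Z^2$. In each disc, at distance $s$ from the center, let
\[
W_j=\max\Big\{0,\ 1+\frac{c'}4(R^2-s^2)-\frac{c'R^2}2\log\frac Rs\Big\}.
\]
Then $0\le W_j\le1$ and $W_j\to1$ in $L^2_{\rm loc}$. On $\{W_j>0\}$ we have $-\Delta W_j=g_j:=c'1_{\{0<W_j<1\}}$, and $g_j\to c$ weak-$*$ in $L^\infty$. The mean of $|\nabla W_j|^2$ over a period equals that of $g_jW_j$, so it is at most $c'$.

Let $w_j=W_j\circ\pi_\eta$. Since $\pi_\eta$ is a submersion, $w_j\to1$ weakly in $H^1_{\rm loc}(\Sigma_\eta)$ and $g_j\circ\pi_\eta\to c$ weak-$*$. For the same reason,
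\begin{equation}\label{layer}
\limsup_{j\to\infty}\|\zeta\nabla w_j\|_2\le C\|\zeta\|_2
\end{equation}
for continuous $\zeta$ supported in a fixed compact neighborhood of $Q$ in $\Sigma_\eta$. Put $K_j=Q\cap\{w_j=0\}$.

Let $f$ be real, and let $v\in H_0^1(\omega)$ be the weak limit of a subsequence of $v_j=G_jf$. Let $\phi\in C_0^\infty(\omega;\R^m)$. Let $\zeta$ be smooth, equal to $1$ on $Q$ and supported near $Q$. The Lipschitz function $(1-\zeta+\zeta w_j)\phi$ belongs to $H_0^1(\omega\setminus K_j)$. Using it as a test function, we get
\begin{equation}\label{limit}
\langle f,\phi\rangle=\mathfrak q(v,\phi)+\int Vv\cdot\phi\,d\sigma+\lim_j\int a(\nabla v_j,\zeta\phi\otimes\nabla w_j)\,d\sigma .
\end{equation}

Let $\zeta_0$ be smooth and supported in the interior of $Q$. By \eqref{layer}, replacing $\zeta$ by $\zeta_0$ in the last integral of \eqref{limit} causes an error of at most $C\|\zeta-\zeta_0\|_2$ in the limit. Extend $v_j$ and $\zeta_0$ with degree $0$, and $\phi$ with degree $2-d$. Recall that $v_j\to v$ in $L^2$ and that $\nabla w_j\to0$ weakly near $Q$. By \eqref{parts} and \eqref{scalar},
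\begin{align*}
\int a(\nabla v_j,\zeta_0\phi\otimes\nabla w_j)\,d\sigma
&=\int D_iw_j\,D_l(\zeta_0\,a_{il}v_j\cdot\phi)\,d\sigma+o(1)\\
&=\int\nabla w_j\cdot\nabla(\zeta_0M_\eta v_j\cdot\phi)\,d\sigma+o(1)\\
&=\int\rho_\eta\,(g_j\circ\pi_\eta)\,\zeta_0M_\eta v_j\cdot\phi\,d\sigma+o(1).
\end{align*}
In the last step we used that $\zeta_0v_j$ is a limit in $H^1$ of functions supported in $\{w_j>0\}$. The right side tends to $c\int\zeta_0\rho_\eta M_\eta v\cdot\phi\,d\sigma$. Letting $\zeta,\zeta_0\to1_Q$ in $L^2$, we conclude from \eqref{limit} that $v=Gf$, where $G$ is the operator of the limit pair.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{counter}]
There is $m'\le m$ with $3m'\le d\le m'(m'+1)$. Since we may add uncoupled Laplace equations to the system, we may assume that $m'=m$. As $p>d/|\lambda_0|$, we can fix $\tau>0$ with $p(|\lambda_0|-2\tau)>d$. Let $\mathcal D$ be the open disc with center $\lambda_0+\tau$ and radius $\tau$.

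\smallskip
\emph{Step 1: a potential.} Let $U$ and $\psi$ be as in Lemma \ref{sub}. Put $\omega=\{x\in\Sigma:\psi>0\}$ and $f=-\LL_\delta(\psi U)$. For all small $\delta\ge0$ we have $f\cdot U>0$ on $\overline\omega$. The matrix
\[
W=\frac{f\otimes f}{f\cdot U}+I-\frac{U\otimes U}{|U|^2}
\]
is then positive definite on $\overline\omega$, is continuous in $(x,\delta)$, and satisfies $WU=f$. Fix $\delta>0$ so small that $W\ge\delta(\tr W)I$ on $\overline\omega$. Then $W=W'+\delta(\tr W')I$, where $W'=W-\frac{\delta\tr W}{1+m\delta}I\ge0$. Thus $W$ takes values in the convex cone generated by the matrices $M_\eta$.

On $\omega$ we have $\LL_\delta(\psi U)+\psi^{-1}W(\psi U)=0$. Also $\psi U\in H_0^1(\omega)$ and $\int_\omega\psi|U|^2d\sigma<\infty$. Hence $\lambda_0+\tau$ is an exponent of $(\omega,\psi^{-1}W)$.

\smallskip
\emph{Step 2: removal of the potential.} The potential $\psi^{-1}W$ is the increasing limit of the bounded potentials $W/\max\{\psi,1/j\}$. Each of these is a bounded almost everywhere limit of finite sums $\sum v_lM_{\eta_l}$, with simple functions $v_l\ge0$. By Vitali's covering theorem, each $v_l$ is in turn a bounded almost everywhere limit of finite sums of terms $c\,1_Q\rho_{\eta_l}$, with $c>0$ and closed balls $Q\subset\Sigma_{\eta_l}$.

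Applying Lemma \ref{persist} at each stage, we find a finite sum $V$ of terms $c\,1_Q\rho_\eta M_\eta$ such that $(\omega,V)$ has an exponent in $\mathcal D$. Lemmas \ref{holes} and \ref{persist} allow us to remove these terms one at a time. We arrive at an open set $\omega'\subset\Sigma$ such that $(\omega',0)$ has an exponent $\lambda\in\mathcal D$.

\smallskip
\emph{Step 3: a Lipschitz cone.} Let $\mathcal C\subset\R^d$ be the cone over $\omega'$, and let $u(x)$ be the corresponding solution of degree $\lambda$. Take $N=d+1$, with variables $(x,t)$, and let $\omega_\infty=(\mathcal C\times\R)\cap\mathbb S^d$. Since $\re\lambda>\lambda_0$, the functions $\nabla u$ and $u/|x|$ are square integrable near the poles $(0,\pm1)$. Cutting off near the poles, we see that $u\in H_0^1(\omega_\infty)$. So $\lambda$ is an exponent of $(\omega_\infty,0)$.

Consider the Lipschitz cones
\[
\mathcal C_j=\{(x,t):t>\Psi_j(x)\},\qquad\Psi_j(x)=j|x|-j^2\operatorname{dist}(x,\R^d\setminus\mathcal C),
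\]
and let $\omega_j=\mathcal C_j\cap\mathbb S^d$. Every compact subset of $\omega_\infty$ lies in $\omega_j$ for large $j$. Moreover $\omega_j\subset\omega_\infty\cup\{t>j|x|\}$. Consequently, if $v$ is a weak limit of functions $v_j\in H_0^1(\omega_j)$, then $\zeta v\in H_0^1(\omega_\infty)$ for each smooth $\zeta$ that vanishes near $(0,1)$. By Hardy's inequality at that pole, $v\in H_0^1(\omega_\infty)$. These facts show that $(\omega_j,0)\to(\omega_\infty,0)$.

By Lemma \ref{persist}, for some $j$ there is a nonzero solution $u(x,t)$ of $\LL_\delta u=0$ in $\mathcal C_j$, homogeneous of some degree $\lambda\in\mathcal D$, whose restriction to $\omega_j$ is in $H_0^1(\omega_j)$.

\smallskip
\emph{Step 4: a bounded domain.} Write the points of $\R^n$ as $(x,y,t)$, with $y\in\R^{n-d-1}$. For a large constant $C_0$, let
\[
\Omega=\{(x,y,t):\ |x|^2+|y|^2<1,\ \Psi_j(x)<t<C_0\}.
\]
This is a bounded Lipschitz domain with connected boundary. The function $u(x,t)$ belongs to $H^1(\Omega)$, solves $\LL_\delta u=0$, and vanishes on $\partial\Omega$ near $0$. In particular $(u)^*\in L^2(\partial\Omega)$.

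Suppose that \eqref{DP} is solvable in $\Omega$. By \cite[Theorem 1.9]{S2}, there is then $r_0>0$ with the following property. If $r<r_0$, and $v$ is a solution with $(v)^*\in L^2$ that vanishes on $\partial\Omega\cap B(Q,3r)$, then $(v)^*$ satisfies a reverse H\"older inequality with exponent $p$, and so belongs to $L^p(\partial\Omega\cap B(Q,r))$. Applying this to $\re u$ and $\operatorname{Im}u$, we see that $(u)^*\in L^p$ near $0$.

On the other hand, take $P\in\mathcal C_j$ with $u(P)\ne0$. There is a surface ball $\Delta\subset\partial\mathcal C_j$, at positive distance from the vertex, such that $|P-Q|<2\operatorname{dist}(P,\partial\mathcal C_j)$ for $Q\in\Delta$. By homogeneity, for all small $s>0$ we have $(u)^*\ge s^{\re\lambda}|u(P)|$ at the boundary points with $(x,t)\in s\Delta$ and $|y|<r/2$. This set has measure $cs^d$, and $d+p\re\lambda<0$. Letting $s\to0$, we see that $(u)^*\notin L^p$ near $0$, a contradiction.
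\end{proof}

Corollary \ref{cor} follows from Theorem \ref{main}(b) and from Theorem \ref{counter} with $d=\min\{n-1,m^2+m\}$. For its last assertion, note that $n-\frac nm+m+1<n-1$ exactly when $n>m^2+2m$.

\begin{remark}
For arbitrary open sets, the two arguments meet at the same dimension. Under \eqref{Leg}, if $n>m(m+1)$, then \eqref{morrey} holds with an exponent greater than $2$ that depends only on $n$ and $m$. If $3m\le n\le m(m+1)$, there is no such exponent. Indeed, Step 2 with $d=n$ gives cones and solutions for which $\int_{\mathcal C\cap B(0,r)}|u|^2dx=cr^{\,n+2\re\lambda}$, with $n+2\re\lambda<2+4\tau$ and $\tau$ arbitrarily small.
\end{remark}

\end{document}
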